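\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\jv}{\langle v\rangle}
\newcommand{\bA}{\mathbb A}
\newcommand{\bB}{\mathbb B}
\newcommand{\bL}{\mathbb L}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\II}{\mathrm{II}}

\begin{document}

\title[Boundary smoothness for the Boltzmann equation]{Smoothness up to the boundary for the non-cutoff Boltzmann equation in convex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Boltzmann equation without cutoff, with angular singularity of order $2s<1$, in a uniformly convex domain with specular reflection. We prove:
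\begin{itemize}
\item If an external force presses the gas against the wall, however weakly, then classical solutions are $C^\infty$ up to the boundary, grazing set included.
\item Without a force, a classical solution is $C^\infty$ up to the boundary as soon as it is so near the single velocity $v=0$.
\item For the linear Boltzmann equation, both statements hold for weak solutions.
\end{itemize}
Thus the loss of smoothness at the grazing set, which occurs for the Kolmogorov equation, disappears when the diffusion is weaker.
\end{abstract}

\maketitle

\section{Introduction}

A dilute gas in a container $\Omega\subset\R^n$, $n\ge2$, subject to a force $E(t,x)$, is described by the Boltzmann equation
\begin{equation}\label{eq:B}
\partial_tF+v\cdot\nabla_xF+E\cdot\nabla_vF=Q(F,F)\quad\text{in }I\times\Omega\times\R^n,
\end{equation}
where $I$ is an open time interval and
\[
Q(G,F)(v)=\int_{\R^n}\int_{\mathbb S^{n-1}}|v-v_*|^\gamma b(\cos\theta)\big(G(v_*')F(v')-G(v_*)F(v)\big)\,d\sigma\,dv_* .
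\]
Here $v'$ and $v_*'$ equal $\frac{v+v_*}2\pm\frac{|v-v_*|}2\sigma$, and $\theta$ is the angle between $\sigma$ and $v-v_*$. As usual, $b$ is supported in $\theta\le\pi/2$. We assume
\begin{equation}\label{eq:kernel}
\gamma>-n,\qquad b(\cos\theta)\asymp\theta^{-(n-1)-2s},\qquad 0<s<\tfrac12 .
\end{equation}
In dimension three this covers the potentials $|x|^{-q}$ for all $q>2$, and hence hard potentials, Maxwell molecules and moderately soft potentials. At the wall we impose specular reflection,
\begin{equation}\label{eq:SR}
F(t,x,v)=F\big(t,x,v-2(v\cdot n_x)n_x\big)\quad\text{for }x\in\partial\Omega,
\end{equation}
with $n_x$ the outward unit normal.

In the absence of walls the equation regularizes. Periodic solutions are $C^\infty$ while their hydrodynamic quantities stay under control \cite{IS}. Smoothness up to a wall is a hypothesis in the theorem of Desvillettes and Villani on convergence to equilibrium \cite{DV}, and much less is known about it. The difficulty is the grazing set $\{x\in\partial\Omega,\ v\cdot n_x=0\}$. The closest results are the following.
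\begin{itemize}
\item For flat walls and no force, the boundary can be removed by mirror symmetry; see \cite{DLSS,De1}.
\item In curved domains without cutoff, there are conditional $L^\infty$ bounds \cite{OS}, and bounded solutions near equilibrium for in-flow and Maxwell boundary conditions \cite{De2}.
\item With cutoff, solutions in convex domains have weighted first derivatives \cite{GKTT}. For diffuse reflection this is also known with a force satisfying $E\cdot n_x>0$ \cite{Cao}. An obstruction to second derivatives was found in \cite{GKTT}.
\item For kinetic Fokker--Planck equations with \eqref{eq:SR}, Ros-Oton and Weidner \cite{RW} proved that the optimal regularity is $C^{4,1}$ in the kinetic scale. For other boundary conditions it is much lower \cite{Zhu,KW1,KW2}. See \cite{KS,OW} for the Landau equation.
\end{itemize}
All of this suggests that a curved wall always limits regularity. For the Boltzmann equation without cutoff, the question is mentioned in \cite{RW} and left untouched:
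\begin{center}
\emph{Can solutions of \eqref{eq:B}--\eqref{eq:SR} be expected to be $C^\infty$ up to a curved wall?}
\end{center}
We show that the answer is yes at every wall against which all grazing particles are pressed.

\subsection{Main results}

A function \emph{decays fast} in a given norm if this norm stays finite after multiplication by any power of $\jv=(1+|v|^2)^{1/2}$. We call $G$ an \emph{admissible density} if
\begin{itemize}
\item $G\ge0$ and $\inf_{t,x}\int G\,dv>0$;
\item for some $\alpha\in(0,1-2s)$ and every $q$, the function $\jv^qG$ is bounded, $C^\alpha$ in $(t,x)$ and $C^{2s+\alpha}$ in $v$, uniformly on $I\times\overline\Omega\times\R^n$.
\end{itemize}
A \emph{classical solution} is an admissible density which satisfies \eqref{eq:SR}, and \eqref{eq:B} in the sense of distributions. The exponent $2s+\alpha$ is what makes $Q(F,F)$ an absolutely convergent integral. No derivative of $F$ is assumed to exist.

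\begin{theorem}\label{thm1}
Assume \eqref{eq:kernel}. Let $\Omega$ be bounded, smooth and uniformly convex, and let $E\in C^\infty(I\times\overline\Omega;\R^n)$ satisfy $E\cdot n_x>0$ on $I\times\partial\Omega$. Then every classical solution belongs to $C^\infty(I\times\overline\Omega\times\R^n)$. Moreover, for all $k,q$ and $I'\Subset I$,
\[
\|\jv^qD^k_{t,x,v}F\|_{L^\infty(I'\times\Omega\times\R^n)}\le C .
\]
The constant depends on $F$ only through the lower bound on its mass density and finitely many of the norms above.
\end{theorem}

To our knowledge, this is the first $C^\infty$ estimate for the Boltzmann equation at a wall that cannot be removed by symmetry. It is a special case of a local result, which says where singularities can be created. Let $\II_x$ be the second fundamental form of $\partial\Omega$, positive for a ball, and put
\[
\cN_{t,x}=\{v:\ v\cdot n_x=0,\ \ E(t,x)\cdot n_x+\II_x(v,v)\le0\}.
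\]
These are the grazing velocities that are not pressed against the wall.

\begin{theorem}\label{thm2}
Assume \eqref{eq:kernel}. Let $\Omega$ and $E$ be smooth, and let $(t_0,x_0)\in I\times\partial\Omega$ with $\II_{x_0}$ positive definite. Let $F$ be a classical solution which is $C^\infty$ up to the boundary near each point of $\{(t_0,x_0)\}\times\cN_{t_0,x_0}$. Then there is a neighborhood $U$ of $(t_0,x_0)$ in $I\times\overline\Omega$ such that $F\in C^\infty(U\times\R^n)$, and all its derivatives decay fast.
\end{theorem}

In the force-free setting of \cite{DV} we have $\cN_{t,x}=\{0\}$.

\begin{corollary}\label{cor}
Assume \eqref{eq:kernel}. Let $E=0$ and let $\Omega$ be bounded, smooth and uniformly convex. A classical solution is $C^\infty$ in $I\times\overline\Omega\times\R^n$ if and only if it is $C^\infty$ near $I\times\partial\Omega\times\{0\}$.
\end{corollary}

Like the theorem of \cite{IS}, these results concern a given solution; we do not construct solutions of \eqref{eq:B}. We also do not decide whether force-free solutions are smooth near $v=0$.

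\subsection{Linear equations}

For the linear equation no regularity beyond the energy class is needed. Write $\cH^{\pm s}=L^2_{t,x}H^{\pm s}_v$.

\begin{theorem}\label{thm3}
Let $G$ and $H$ be smooth, with all derivatives decaying fast, and let $G$ be an admissible density. Let $F$ decay fast in $\cH^s$ and solve
\begin{equation}\label{eq:L}
\partial_tF+v\cdot\nabla_xF+E\cdot\nabla_vF=Q(G,F)+H
\end{equation}
together with \eqref{eq:SR}. Then the smoothness assertions of Theorems \ref{thm1} and \ref{thm2} and of Corollary \ref{cor} hold for $F$.
\end{theorem}

Here \eqref{eq:SR} is imposed on $\{v\cdot n_x\ne0\}$. The boundary is non-characteristic there, so $F$ has a distributional trace. No compatibility condition is required of $G$ or $H$. In contrast, for the Kolmogorov equation a smooth source can produce a solution that is not $C^5$ \cite{RW}.

\subsection{Strategy of the proof}

The guiding idea comes from \cite[Section 3.2]{RW}. Regularity at the grazing set is decided by a stationary problem in the normal position $y$ and the normal velocity $w$. One studies this problem by differentiating along its scaling, and by asking which polynomial sources admit polynomial solutions compatible with the reflection. For the Kolmogorov equation the scaling is $(\lambda^3y,\lambda w)$, and solvability fails in degree five, where a Tricomi function appears.

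When $2s<1$, the acceleration towards the wall is of higher order than the collisions. The scaling becomes $(\lambda^2y,\lambda w)$, and the model problem is
\[
Tf+|D_w|^{2s}f=h\quad\text{in }\{y>0\},\qquad f(0,w)=f(0,-w),\qquad T=w\partial_y-\partial_w .
\]
The operator $T$ describes a bouncing ball. It is the standard model for gliding rays \cite{Mel}, and its invariant $r^2=w^2+2y$ is the kinetic distance of \cite{Guo,GKTT}.

The following observation motivates the proof. Every polynomial is the sum of a polynomial in $r^2$ and of $Tq$, where $q$ is a polynomial with $q(0,w)=q(0,-w)$. So only the equation averaged over the orbits can resonate. Now write $y=|Y|^2/2$ with $Y\in\R^2$. The orbits become spheres in $\R^3$, and by Archimedes' theorem on spherical zones, time averages become surface averages. The averaged operator is therefore a multiple of \emph{the fractional Laplacian in $\R^3$}. The grazing set is an interior point for this elliptic operator, and nothing plays the role of the Tricomi function.

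We turn this into two inductions. The first gives infinite regularity along the wall and along the scaling flow. It is a hypoelliptic bootstrap in the spirit of \cite{AMUXY}, combined with a crude form of Bony's paralinearization \cite{Bon}. The second takes place in $\R^3$. There the non-radial part of the solution gains $1-2s$ derivatives from the transport, and the radial part gains regularity from the collisions. Unlike \cite{RW} we use no compactness, because all constants must grow at most polynomially in $v$.

\subsection{Organization of the paper}

Section \ref{sec:prelim} contains the estimates for $Q$, the choice of coordinates and the regularity scales. Section \ref{sec:1d} treats the one-dimensional problem. The two inductions are carried out in Sections \ref{sec:conormal} and \ref{sec:grazing}.

\section{Preliminaries}\label{sec:prelim}

We treat \eqref{eq:B} and \eqref{eq:L} together. Thus $F$ solves \eqref{eq:L} and decays fast in $\cH^s$, locally in $(t,x)$. The density $G$ is admissible, $H$ is smooth with fast decaying derivatives, and one of the following holds:
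\begin{center}
(N) $G=F$;\qquad (L) $G$ is smooth and its derivatives decay fast.
\end{center}
The exponent $N$ may increase from line to line. From now on $v=(v',v_n)$ with $v'\in\R^{n-1}$.

\subsection{The collision operator}

Carleman's representation and the cancellation lemma \cite{ADVW,Sil} give
\begin{equation}\label{eq:carleman}
Q(A,f)(v)=\int_{\R^n}A(v+z_*)\int_{z\perp z_*}\big(f(v+z)-f(v)\big)k(z_*,z)\,dz\,dz_*+c_A(v)f(v).
\end{equation}
Here $c_A$ is a multiple of $A*|\cdot|^\gamma$, the function $k$ depends only on $|z_*|$ and $|z|$, and
\[
k\asymp|z_*|^{\gamma+2s}|z|^{1-n-2s}\mathbf 1_{|z|\le|z_*|}.
\]
Exchanging the integrals, the first term becomes $\int(f(v+z)-f(v))K_A(v,z)\,dz$, where
\[
K_A(v,z)=|z|^{-1}\int_{z_*\perp z}A(v+z_*)\,|z_*|\,k(z_*,z)\,dz_*
\]
is even in $z$. Since $\langle v+z_*\rangle^{-1}\le2\jv\langle z_*\rangle^{-1}$, for every $L$ there is $N$ with
\begin{equation}\label{eq:K}
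|K_A(v,z)|\le C\|\jv^NA\|_{L^\infty}\,\jv^N|z|^{-n-2s}\langle z\rangle^{-L}.
\end{equation}
Applying this to increments of $A$, we see that $K_A$ inherits the H\"older regularity of $A$ in $v$. So does $c_A$.

\begin{lemma}\label{lem:Q}
Let $A,A_0,A_1$ be functions of $v$ which decay fast in $C^{2s+\alpha}$.
\begin{enumerate}
\item[(i)] We have
\begin{align*}
\|\jv^{-N}Q(A,f)\|_{H^{-s}}&\le C\|\jv^NA\|_{C^{2s+\alpha}}\|f\|_{H^s},\\
\|\jv^{-N}Q(A,f)\|_{L^2}&\le C\|\jv^NA\|_{L^2}\|f\|_{C^{2s+\alpha}}.
\end{align*}
\item[(ii)] Let $A\ge0$ have positive mass. Let $\omega>0$, with $\omega$, $1/\omega$ and $\nabla\omega$ of polynomial growth. Then
\[
-\int\omega\,Q(A,f)f\,dv\ge c\|\jv^{-N}f\|_{H^s}^2-C\|\jv^Nf\|_{L^2}^2 .
\]
\item[(iii)] Let $0<\rho\le1$ and $\psi(v)=(v'+h',\,m(v')v_n+m_1(v'))$, with $|h'|\le\rho$ and $\frac12\le m\le2$. Assume that $(m-1)/\rho$, $m_1/\rho$ and their gradients grow polynomially, and that $\rho^{-\alpha}(A_1-A_0)$ decays fast in $L^\infty$, uniformly in $\rho$. Then, with $\eps_1=\frac12\min(\alpha,2s)$,
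\[
\big\|\jv^{-N}\big(Q(A_1,f)\circ\psi-Q(A_0,f\circ\psi)\big)\big\|_{H^{-s}}\le C\rho^{\eps_1}\|\jv^Nf\|_{H^s}.
\]
\end{enumerate}
\end{lemma}

Estimates like (i) and (ii) are classical \cite{ADVW,AMUXY}. The rough versions above have short proofs.

\begin{proof}
(i) By \eqref{eq:carleman},
\[
|Q(A,f)|\le C\|f\|_{C^{2s+\alpha}}\,|A|*\big(|\cdot|^{\gamma+2s}+|\cdot|^\gamma\big),
\]
which gives the second bound. For the first, let $V=B^{2s}_{2,1}$, with norm $\|f\|_{L^2}+\int\|f(\cdot+z)-f\|_{L^2}|z|^{-n-2s}dz$. By \eqref{eq:K} and Minkowski's inequality, $\jv^{-N}Q(A,\cdot)$ maps $V$ to $L^2$. The contributions of $c_A$ and of $|z|\ge1$ are bounded on $L^2$. The remaining part of $Q(A,\cdot)$ has the adjoint
\[
\varphi\mapsto\int_{|z|<1}\big(\varphi(v+z)-\varphi(v)\big)K_A(v+z,z)\,dz+\varphi(v)\int_{|z|<1}\big(K_A(v+z,z)-K_A(v,z)\big)\,dz .
\]
The last integral converges absolutely, because $K_A$ is $C^{2s+\alpha}$ in $v$. Hence $\jv^{-N}Q(A,\cdot)$ also maps $L^2$ to $V'$. Real interpolation gives the bound from $H^s$ to $H^{-s}$.

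(ii) Again only $|z|<1$ matters. With $f^+=f(v+z)$, write
\[
-f(f^+-f)=\tfrac12(f^+-f)^2-\tfrac12\big((f^+)^2-f^2\big).
\]
By the adjoint formula, the second term contributes $O(\|\jv^Nf\|^2_{L^2})$.

For the first term, choose $R$ and $\delta<1$ so that half of the mass of $A$ lies in $B_R$ outside any given tube of radius $\delta$. Fix $v$ and a frequency $\eta$. Suppose that $v+z_*$ lies in $B_R$ and outside the tube around $v+\R\eta$. Then $\delta\le|z_*|\le R+|v|$, and the projection of $\eta$ onto $z_*^\perp$ has length at least $\delta|\eta|/(R+|v|)$. So \eqref{eq:carleman} yields
\[
\int_{|z|<1}(1-\cos\eta\cdot z)K_A(v,z)\,dz\ge c\jv^{-N}|\eta|^{2s}\qquad\text{for }|\eta|\ge C\jv .
\]
By Plancherel's theorem, the claim holds for the kernel frozen at any $v_0$, with constants polynomial in $\langle v_0\rangle$. By the H\"older continuity of $K_A$, it persists for $f$ supported in a ball of radius $c\langle v_0\rangle^{-N}$ around $v_0$. We glue these estimates with a partition of unity $\sum\chi_i^2=1$, using
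\[
\sum_i(\chi_i^+f^+-\chi_if)^2=(f^+-f)^2+ff^+\sum_i(\chi_i^+-\chi_i)^2 .
\]
The last term contributes $O(\|\jv^Nf\|_{L^2}^2)$.

(iii) Up to weights, both operators are bounded from $L^2$ to $V'$. By interpolation it suffices to bound their difference from $V$ to $L^2$ by $C\rho^{2\eps_1}$. The difference equals
\begin{multline*}
\int\big(f(\psi(v)+z)-f(\psi(v))\big)\big(K_{A_1}(\psi(v),z)-K_{A_0}(v,z)\big)dz+\big(c_{A_1}(\psi(v))-c_{A_0}(v)\big)f(\psi(v))\\
+\int\big(f(\psi(v)+z)-f(\psi(v+z))\big)K_{A_0}(v,z)\,dz .
\end{multline*}
The first line gains $\rho^\alpha$, by \eqref{eq:K}.

In the second line, the two arguments of $f$ differ by at most $C\rho|z|\langle z\rangle^N\jv^N$. As functions of $v$, their convex combinations are triangular maps with Jacobian in $[\frac12,2]$. So the weighted $L^2$ norm of the increment is bounded by the $L^2$ modulus of continuity of $f$ at $\rho|z|\langle z\rangle^N$. Integration against \eqref{eq:K} gives $C\rho^{2s}\|f\|_V$.
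\end{proof}

\subsection{Flattening the boundary}

Fix $(t_0,x_0)$ as in Theorem \ref{thm2}. We use boundary normal coordinates $(x',y)$, with $y=\operatorname{dist}(x,\partial\Omega)$, on a small set $U=U'\times[0,y_0)$, where $U'$ is open in the variables $(t,x')$. We express $v$ in a smooth orthonormal frame whose last vector is $\nabla y$.

This does not change $Q$, and \eqref{eq:SR} says that $F$ is even in $v_n$ at $y=0$. In the transport operator, the coefficient of $\partial_y$ is $v_n$ and that of $\nabla_{v'}$ is $O(1+|v'||v|)$. The coefficient of $\partial_{v_n}$ is $-\kappa_0$, where
\[
\kappa_0(t,x,v')=-E\cdot\nabla y-D^2y(v,v).
\]
It does not depend on $v_n$, and it equals $E\cdot n_x+\II_x(v',v')$ at $y=0$.

Choose $0\le\beta\in C_c^\infty(\R^{n-1})$, supported close to the compact set $\cN_{t_0,x_0}$, such that
\[
\kappa:=\kappa_0+\beta\asymp\langle v'\rangle^2\quad\text{on }U,
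\]
after shrinking $U$. If $\cN_{t_0,x_0}$ is empty, take $\beta=0$. Let $\chi(v_n)$ be a cutoff with small support, equal to one near $0$. Then
\[
-\kappa_0\partial_{v_n}=-\kappa\partial_{v_n}+\beta\,\frac{1-\chi}{v_n}\,v_n\partial_{v_n}+\beta\chi\,\partial_{v_n}.
\]
By hypothesis $\beta\chi\partial_{v_n}F$ is smooth, so we absorb it into $H$. Let $X$ be the remaining transport operator. For any cutoff $\zeta\in C_c^\infty(U)$, the function $f=\zeta F$ is even at $y=0$ and satisfies
\begin{equation}\label{eq:f}
Xf=Q(G,f)+(X\zeta)F+\zeta H .
\end{equation}

Now put $w=v_n/\sqrt\kappa$ and $\xi=(t,x',v')\in\R^{2n-1}$. In the coordinates $(\xi,y,w)$ define
\[
Z_i=\partial_{\xi_i}\ \ (i\ge1),\qquad Z_0=w\partial_w+2y\partial_y,\qquad W=w\partial_w,\qquad T=w\partial_y-\partial_w .
\]
By the chain rule,
\begin{equation}\label{eq:X1}
X=\sqrt\kappa\,T+\sum_{i\ge1}c_iZ_i+c_*W,\qquad|c_*|\le C\jv\le C\sqrt\kappa\,\langle w\rangle .
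\end{equation}
The coefficients are smooth and their derivatives grow polynomially. Indeed, $c_*$ is $-\frac12X\log\kappa$ plus a bounded term.

Set $r^2=w^2+2y$ and $\vartheta=w^2/r^2$. Then $Tr=0$ and $W=\vartheta Z_0-(1-\vartheta)wT$. Therefore
\begin{equation}\label{eq:X2}
X=aT+\sum_{i\ge0}c_iZ_i,\qquad c_0=c_*\vartheta,\qquad a=\sqrt\kappa-c_*(1-\vartheta)w .
\end{equation}
Since $(1-\vartheta)|w|\langle w\rangle\le C\sqrt y$, we have $a\ge\frac12\sqrt\kappa$ if $y_0$ is small.

Let $\mathcal M$ be the class of smooth functions of $(\xi,y,w,\vartheta)$ with polynomially growing derivatives. It contains $a^{\pm1}$ and the $c_i$. It is stable under the $Z_i$ and $W$, because $Z_0\vartheta=0$ and $W\vartheta=2\vartheta(1-\vartheta)$.

The elements of $\mathcal M$ are multipliers on $\cH^{\pm s}$, up to a polynomial weight. To see this, write them as superpositions of smooth functions times $\mathbf 1_{\{\vartheta>\vartheta_0\}}$. For fixed $y$ this is the indicator of two half-spaces, which is a multiplier on $H^{\pm s}$ because $s<\frac12$ \cite{Str}.

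\subsection{Orders of regularity}

Let $\cB$ be $L^2$ or $\cH^{\pm s}$. For a family $u_\lambda$, $\lambda\to0$, we write $u_\lambda=O(\lambda^\sigma)$ in $\cB$ if for every $\eps>0$ there are $N$ and $C$ with
\[
\|\jv^{-N}u_\lambda\|_\cB\le C\lambda^{\sigma-\eps}.
\]
It makes no difference whether the norms are taken in $v$ or in $(v',w)$.

Suppose that, in addition, $\|\jv^qu_\lambda\|_\cB\le C_q\lambda^{-C}$ for all $q$. Then, by interpolation, $\jv^{-N}$ may be replaced by any weight $\jv^q$. This applies to all averages of $F$ and $G$ below, and we use it without comment to supply the weights in Lemma \ref{lem:Q}.

We work with three abelian groups of transformations $\tau_h$:
\begin{itemize}
\item $\bA$, generated by $Z_0,\dots,Z_{2n-1}$;
\item $\bB$, generated by $\bA$ and $W$;
\item $\bL$, the translations of $(\xi,p)$, where $p=(Y,w)\in\R^3$ and $y=|Y|^2/2$.
\end{itemize}
For $\bL$, functions of $(y,w)$ are regarded as functions of $p$. This changes $L^2$ norms only by a constant factor. Each $\tau_h$ moves the position and time independently of $v$, and acts on $v$ by a map $\psi$ as in Lemma \ref{lem:Q}(iii), with $\rho=|h|$. The group $\bA$ preserves the boundary condition.

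For any of these groups, or for the flow of $W$, put
\[
J_\lambda=\int\varphi(h)\,\tau_{\lambda h}\,dh,\qquad P_\lambda=J_\lambda-J_{2\lambda}.
\]
Here $\varphi\in C_c^\infty$ is even, has integral one, and has vanishing moments of orders $1,\dots,M$. The integer $M$ is as large as needed. For $\bL$ we take $\varphi$ radial in $p$.

We say that $g$ has \emph{order $\sigma\ge0$ in $\cB$}, for the group in question, if $(1-J_\lambda)g=O(\lambda^\sigma)$. Write $D^k$ for a product of $k$ generators. The following standard facts on Besov regularity follow from Taylor's formula in $h$ and summation over dyadic scales.
\begin{enumerate}
\item[(a)] For $\sigma>0$, the function $g$ has order $\sigma$ if and only if $P_\lambda g=O(\lambda^\sigma)$. Equivalently, $g=g^<_\lambda+g^>_\lambda$ with $g^>_\lambda=O(\lambda^\sigma)$ and $D^kg^<_\lambda=O(\lambda^{-k})$ for all $k$.
\item[(b)] If $D^kg_\lambda=O(\lambda^{-(1-\delta)k})$ for all $k$, then $P_\lambda g_\lambda=O(\lambda^{\delta M})$.
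\item[(c)] Multipliers preserve the order. Here we allow the class $\mathcal M$ for $\bA$ and $\bB$, and its elements independent of $\vartheta$ for $\bL$.
\item[(d)] Let $\cP_\lambda$ denote any finite sum of operators
\[
g\mapsto\int\varphi_1(h)\,m(\lambda h,\cdot)\,\tau_{\lambda h}g\,dh,
\]
where $m$ is a smooth family of multipliers and $\varphi_1\in C_c^\infty$ has vanishing moments from order zero to an order larger than $\sigma$. If $g$ has order $\sigma$, then $\cP_\lambda g=O(\lambda^\sigma)$.
\end{enumerate}
An order for $F$ or $G$ always refers to their products with arbitrary cutoffs in $U$. Gains called $\eps$ will be bounded below as long as $\sigma$ stays bounded.

\subsection{Linearizing the collision term}

\begin{lemma}\label{lem:para}
Consider the group $\bB$ or $\bL$. Suppose that $F$ has order $\sigma$ in $\cH^s$, and that $G$ has order $\sigma_1\ge\sigma$ in $L^2$. Then $Q(G,f)$ has order $\sigma$ in $\cH^{-s}$. If $\sigma_1>\sigma$, there is $\eps>0$ such that
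\[
P_\lambda Q(G,f)-Q(G,P_\lambda f)=O(\lambda^{\sigma+\eps})\quad\text{in }\cH^{-s}.
\]
In the case of $\bB$, the operator $P_\lambda$ may be that of the subgroup $\bA$.
\end{lemma}

\begin{proof}
Put $G^<=J_\mu G$ and $G^>=G-G^<$, and split $f$ in the same way. Then
\[
Q(G,f)=Q(G^<,f^<)+Q(G^>,f^<)+Q(G,f^>).
\]

In the variables $(t,x,v)$, the operator $Q$ obeys the Leibniz rule for the fields
\[
\partial_t,\quad\partial_{x'},\quad y\partial_y,\quad\partial_{v'},\quad v\cdot\nabla_v .
\]
For the last field there is an additional constant multiple of $Q$, by homogeneity. These fields and the generators of $\bB$ are linear combinations of each other, with smooth coefficients of polynomial growth. The same holds for $\bL$ and the fields $\partial_t,\partial_{x'},\partial_Y,\partial_v$. Hence Lemma \ref{lem:Q}(i) gives $D^kQ(G^<,f^<)=O(\mu^{-k})$ in $\cH^{-s}$.

Next, $Q(G^>,f^<)=O(\mu^{\sigma_1})$ in $\cH^{-s}$. In case (N) this is the second bound in Lemma \ref{lem:Q}(i), since $f^<$ is bounded in $C^{2s+\alpha}_v$. In case (L) it follows from the first bound, since $G$ is smooth. Finally $Q(G,f^>)=O(\mu^\sigma)$. The first claim now follows from (a).

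For the second claim take $\mu=\lambda^{1-\delta}$. By (b), both $P_\lambda Q(G^<,f^<)$ and $Q(G,P_\lambda f^<)$ are $O(\lambda^{\delta M})$. We apply Lemma \ref{lem:Q}(iii) at each $(t,x)$, using that $G$ is $C^\alpha$ in $(t,x)$, and integrate in $h$. This gives
\[
P_\lambda Q(G,f^>)-Q(G,P_\lambda f^>)=O(\lambda^{\eps_1}\mu^\sigma).
\]
The total error is $O(\lambda^{\delta M}+\mu^{\sigma_1}+\lambda^{\eps_1}\mu^\sigma)$. Choose $\delta$ small, and then $M$ large.
\end{proof}

\subsection{Two consequences of the boundary condition}

We use Bouchut's averaging lemma \cite{Bou} in the following form. If $u\in L^2_{t,x}H^s_v$ is supported in $\{|v|\le1\}$ and $(\partial_t+v\cdot\nabla_x)u\in L^2_{t,x}H^{-1}_v$, then $u\in H^{\eps_0}_{t,x,v}$ for $\eps_0=s/(2+s)$, with the corresponding estimate.

\begin{lemma}\label{lem:bdry}
Let $u$ be supported in a compact subset of $U$ in the variables $(t,x)$, and let $u$ be even at $y=0$. Assume that $\jv^{-N}u\in\cH^s$ and $\jv^{-N}Xu\in\cH^{-s}$.
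\begin{enumerate}
\item[(i)] There is $N'$ such that, for small $\tau_h\in\bA$,
\[
\|\jv^{-N'}(\tau_h-1)u\|_{L^2}\le C|h|^{\eps_0}\big(\|\jv^{-N}u\|_{\cH^s}+\|\jv^{-N}Xu\|_{\cH^{-s}}\big).
\]
\item[(ii)] If $u$ and all $Z_iu$ decay fast in $\cH^s$, then $|\langle Xu,u\rangle|\le C\|\jv^{N'}u\|_{L^2}^2$ for some $N'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\chi_\delta=\chi(r/\delta)$, where $\chi$ vanishes near $0$ and equals one on $[1,\infty)$. By \eqref{eq:X2}, $X\chi_\delta=c_0Z_0\chi_\delta$. This is polynomially bounded, uniformly in $\delta$, and tends to zero almost everywhere. The $\chi_\delta$ are uniformly bounded multipliers on $\cH^{\pm s}$, and they converge strongly to the identity. So the set $r=0$ contributes no boundary terms.

(i) Use the velocities dual to the coordinates $(x',y)$. Then $X$ is free transport plus a first order operator in velocity. Extend $u$ by the reflection $(y,v_n)\mapsto(-y,-v_n)$. The two traces agree, so no measure appears on $y=0$. The reflected acceleration is locally bounded and smooth in velocity. Hence the free transport derivative of the extension lies in $L^2_{t,x}H^{-1}_v$, locally in $v$.

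Apply the averaging lemma on unit balls in velocity. By Galilean invariance, the constants grow polynomially with the center. Thus $\jv^{-N'}u\in H^{\eps_0}$. The flows in $\bA$ are smooth and preserve the half-space, so (i) follows by interpolation between $L^2$ and $H^1$.

(ii) By \eqref{eq:X2}, $Tu\in\cH^{-s}$ up to a weight. Where $r>0$, the fields $T$ and $Z_i$ span all directions. So $u\in H^{1-s}$ locally in $\{r>0\}$, up to $y=0$. Since $1-s>\frac12$, Green's formula applies to $\langle Xu,\chi_\delta u\rangle$, after a cutoff at large velocities. The boundary flux is the integral of an odd function of $v_n$, and so it vanishes. Remove the cutoffs. What remains is $-\frac12\int u^2\operatorname{div}X$.
\end{proof}

\section{The one-dimensional problem}\label{sec:1d}

In this section $\xi$ is absent. In the variable $p=(Y,w)\in\R^3$ we have $r=|p|$ and $Z_0=p\cdot\nabla_p$. Let $\Pi$ denote the mean over spheres centered at the origin.

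On functions of $(y,w)$, the rotation fields $R_k=Y_k\partial_w-w\partial_{Y_k}$ and $R_3=Y_1\partial_{Y_2}-Y_2\partial_{Y_1}$ act by
\begin{equation}\label{eq:rot}
R_kf=-Y_k\,Tf\quad(k=1,2),\qquad R_3f=0 .
\end{equation}
For $f\in L^2$ with $Tf\in L^2_yH^{-s}_w$, these identities hold in the sense of distributions on all of $\R^3$. Indeed, cutoffs of the axis $Y=0$ at scale $\delta$ have gradients bounded in $L^2_{\rm loc}$, and these gradients are supported in $|Y|\le\delta$.

The next result takes the place of the half-space Liouville theorem of \cite{RW}.

\begin{proposition}\label{prop:1d}
Let $f\in L^2(\R_+\times\R)$ have bounded support, and let $h=Tf\in L^2_yH^{-s}_w$.
\begin{enumerate}
\item[(i)] If $f$ is even at $y=0$, then $\Pi h=0$.
\item[(ii)] If $h$ and $Z_0h$ belong to $H^\nu(\R^3)$ for some $\nu\in\R$, then
\[
\|f-\Pi f\|_{H^{\nu+1}(\R^3)}\le C\big(\|h\|_{H^\nu}+\|Z_0h\|_{H^\nu}+\|f\|_{L^2}\big).
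\]
\item[(iii)] Every radial function $\Phi$ on $\R^3$ satisfies
\[
\|\Phi\|_{H^{\nu+s}}\le C\|\langle D_w\rangle^s\Phi\|_{H^\nu}.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
(i) Let $\phi$ be smooth and radial, and suppose first that it vanishes near $r=0$. Since $T\phi=0$,
\[
\iint h\phi\,dy\,dw=-\int w\,f(0,w)\,\phi(0,w)\,dw=0 .
\]
The general case follows by using $\chi_\delta\phi$, as in Lemma \ref{lem:bdry}.

(ii) Take the Fourier transform in $p$, and write the dual variable as $\eta=\rho\omega$ with $\omega\in\mathbb S^2$. The transform commutes with rotations and with $\Pi$. It turns $Y_k$ into $i\partial_{\eta_k}$, which is $i\omega_k\partial_\rho$ plus $\rho^{-1}$ times a tangential derivative. By \eqref{eq:rot} and the spectral gap of the sphere, for $\rho\ge1$,
\begin{align*}
\|(1-\Pi)\hat f(\rho\,\cdot)\|_{L^2(\mathbb S^2)}
&\le C\sum_k\|R_k\hat f(\rho\,\cdot)\|_{H^{-1}(\mathbb S^2)}\\
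&\le\frac C\rho\Big(\|\rho\partial_\rho\hat h(\rho\,\cdot)\|_{L^2(\mathbb S^2)}+\|\hat h(\rho\,\cdot)\|_{L^2(\mathbb S^2)}\Big).
\end{align*}
Now $\rho\partial_\rho\hat h=-\widehat{Z_0h}-3\hat h$. Square, multiply by $\rho^{2\nu+4}$ and integrate over $\rho\ge1$.

(iii) The mean of $\langle\eta_3\rangle^{2s}$ over the sphere $|\eta|=\rho$ is comparable to $\langle\rho\rangle^{2s}$.
\end{proof}

Part (ii) gains a full derivative from $T$, provided that the scaling derivative is already under control. The next section provides that control.

\section{Regularity along the wall and along the scaling flow}\label{sec:conormal}

\begin{proposition}\label{prop:conormal}
For the group $\bB$, the function $F$ has every order in $\cH^s$. Consequently $Xf$ and $Tf$ have every order in $\cH^{-s}$.
\end{proposition}

Only the subgroup $\bA$ commutes well with the transport, while the collisions require the whole of $\bB$. The following two lemmas reconcile this. The first is a version of Friedrichs' commutator lemma.

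\begin{lemma}\label{lem:comm}
For the group $\bA$, we have $[X,P_\lambda]f=\lambda\cP_\lambda(Xf)+\cP_\lambda f$.
\end{lemma}

\begin{proof}
The $Z_i$ commute with $\tau_h$, and $T\tau_h=e^{h_0}\tau_hT$. So \eqref{eq:X2} gives
\[
X\tau_h-\tau_hX=(ae^{h_0}-\tau_ha)\,\tau_hT+\sum_i(c_i-\tau_hc_i)\,\tau_hZ_i .
\]
The coefficients vanish at $h=0$. Substituting $T=a^{-1}(X-\sum c_iZ_i)$, we obtain
\[
X\tau_h-\tau_hX=\sum_kh_k\Big(m_k\,\tau_hX+\sum_im_{ki}\,\tau_hZ_i\Big),
\]
with smooth families $m_k,m_{ki}$ in $\mathcal M$. Replace $h$ by $\lambda h$ and integrate against the kernel of $P_\lambda$. In the last sum, use $\lambda\tau_{\lambda h}Z_i=\partial_{h_i}\tau_{\lambda h}$ and integrate by parts.
\end{proof}

\begin{lemma}\label{lem:W}
Suppose that, for $\bB$, the function $f$ has order $\sigma$ in $\cH^s$ and $Xf$ has order $\sigma$ in $\cH^{-s}$. Let $\cB$ be $L^2$ or $\cH^s$. If $f$ has order $\sigma+\eps$ in $\cB$ for $\bA$, then it has order $\sigma+\eps'$ in $\cB$ for $\bB$, for some $\eps'>0$.
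\end{lemma}

\begin{proof}
It suffices to treat the flow of $W$. Superscripts indicate the group. Let $\mu=\lambda^{1-\delta}$, where $\delta>0$ is so small that $(1-\delta)(\sigma+\eps)>\sigma$. Then $P^W_\lambda(1-J^{\bA}_\mu)f=O(\mu^{\sigma+\eps})$ in $\cB$, and it remains to estimate $P_\lambda^WJ_\mu^{\bA}f$.

Integration by parts gives $P^W_\lambda=\lambda\cP^W_\lambda W$, where $\cP_\lambda^W$ has constant coefficients. By \eqref{eq:X2} and the formula for $W$ preceding it,
\[
Wf=\sum_iZ_i(m_if)+mf+wg,\qquad g=-\frac{1-\vartheta}a\,Xf,
\]
with $m_i,m\in\mathcal M$.

The operator $J^{\bA}_\mu Z_i$ is $\mu^{-1}$ times an average over $\bA$, and it commutes with $\cP^W_\lambda$. By (c) and (d), the terms containing $m_i$ and $m$ contribute $O(\lambda\mu^{-1}\lambda^\sigma)=O(\lambda^{\sigma+\delta})$ in $\cH^s$.

The function $g$ has order $\sigma$ in $\cH^{-s}$. The flows multiply $w$ by constants, so $\cP^W_\lambda J^{\bA}_\mu(wg)=wk_\lambda$, where $k_\lambda$ is an average of $g$ of the same type. By (d), $k_\lambda=O(\lambda^\sigma)$ in $\cH^{-s}$. Letting the derivatives fall on the kernels, we also get that $Wk_\lambda$ and $\nabla_{v'}k_\lambda$ are $O(\lambda^{\sigma-1})$ in $\cH^{-s}$.

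Since $\partial_w(wk_\lambda)=k_\lambda+Wk_\lambda$, it follows that $wk_\lambda=O(\lambda^{\sigma-1})$ in $L^2_{t,x}H^{1-s}_v$. By interpolation, $wk_\lambda=O(\lambda^{\sigma-2s})$ in $\cH^s$. So this term contributes $O(\lambda^{\sigma+1-2s})$, which is a gain because $2s<1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:conormal}]
Suppose that $F$ has order $\sigma$ in $\cH^s$ for $\bB$. This is true for $\sigma=0$. By \eqref{eq:f} and Lemma \ref{lem:para}, $Xf$ has order $\sigma$ in $\cH^{-s}$. Let $u=P^{\bA}_\lambda f$, which is even at $y=0$.

\textbf{Step 1: gain in $L^2$.} We have $u=O(\lambda^\sigma)$ in $\cH^s$. By Lemma \ref{lem:comm}, $Xu=O(\lambda^\sigma)$ in $\cH^{-s}$. With $\mu=\lambda^{1/2}$, Lemma \ref{lem:bdry}(i) and (b) yield
\[
u=(1-J^{\bA}_\mu)u+P^{\bA}_\lambda J^{\bA}_\mu f=O(\lambda^{\sigma+\eps_0/2})+O(\lambda^{M/2})\quad\text{in }L^2 .
\]
By Lemma \ref{lem:W}, $f$ has some order $\sigma_1>\sigma$ in $L^2$ for $\bB$. The cutoff was arbitrary, so this holds for $F$. It also holds for $G$, in both cases (N) and (L).

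\textbf{Step 2: gain in $\cH^s$.} By \eqref{eq:f} and Lemma \ref{lem:comm}, $Xu=Q(G,u)+e_\lambda$, where
\[
e_\lambda=\big(P^{\bA}_\lambda Q(G,f)-Q(G,P^{\bA}_\lambda f)\big)+P^{\bA}_\lambda\big((X\zeta)F+\zeta H\big)+\lambda\cP_\lambda(Xf)+\cP_\lambda f .
\]
By Step 1 and Lemma \ref{lem:para}, $e_\lambda=O(\lambda^{\sigma+\eps})$ in $\cH^{-s}$. Test the equation with $u$. Lemmas \ref{lem:bdry}(ii) and \ref{lem:Q}(ii) give
\[
c\|\jv^{-N}u\|^2_{\cH^s}\le C\|\jv^Nu\|^2_{L^2}+|\langle e_\lambda,u\rangle|=O(\lambda^{2\sigma_1})+O(\lambda^{2\sigma+\eps}).
\]
Hence $f$ has an order larger than $\sigma$ in $\cH^s$ for $\bA$. By Lemma \ref{lem:W}, the same is true for $\bB$.

The gain is bounded below for bounded $\sigma$, so every order is reached in finitely many steps. The assertions on $Xf$ and $Tf$ follow from Lemma \ref{lem:para} and \eqref{eq:X1}.
\end{proof}

\section{Regularity at the grazing set}\label{sec:grazing}

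From now on, orders and the operators $J_\lambda,P_\lambda$ refer to $\bL$ unless stated otherwise. Order $\sigma$ in $L^2$ then means $H^{\sigma'}$ regularity in $(\xi,p)$ for all $\sigma'<\sigma$, with a polynomial weight.

\begin{lemma}\label{lem:interp}
Suppose that $g$ has order $\sigma$ in $\cB$, and has every order in $\cB$ for $\bB$. Then every derivative $D^kg$ along generators of $\bB$ has order $\sigma$ in $\cB$.
\end{lemma}

\begin{proof}
Let $\mu=\lambda^\delta$. Then $D^kg-D^kJ^{\bB}_\mu g$ is smaller than any prescribed power of $\lambda$, if $M$ is large. The operator $D^kJ^{\bB}_\mu$ is $\mu^{-k}$ times an average of affine maps of $(\xi,p)$ close to the identity. Such maps preserve decompositions as in (a). So $D^kg$ has order $\sigma-C\delta$, and $\delta>0$ is arbitrary.
\end{proof}

\begin{proposition}\label{prop:grazing}
For the group $\bL$, the function $F$ has every order in $\cH^s$.
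\end{proposition}

\begin{proof}
Suppose that $F$ has order $\sigma$ in $\cH^s$. This is true for $\sigma=0$. By Proposition \ref{prop:conormal} and Lemma \ref{lem:interp}, all $\bB$-derivatives of $f$ have order $\sigma$ in $\cH^s$. Put $h=Tf$. By \eqref{eq:f} and \eqref{eq:X1},
\begin{equation}\label{eq:h}
h=\kappa^{-1/2}Q(G,f)+g,
\end{equation}
where
\[
g=\kappa^{-1/2}\Big((X\zeta)F+\zeta H-\sum_{i\ge1}c_iZ_if-c_*Wf\Big).
\]
All coefficients here are smooth in $(\xi,p)$, so $g$ has order $\sigma$ in $\cH^s$. By Lemma \ref{lem:para}, $h$ has order $\sigma$ in $\cH^{-s}$. By Proposition \ref{prop:conormal} and Lemma \ref{lem:interp}, so do all its $\bB$-derivatives. In particular $h$, $Z_0h$ and all their $\xi$-derivatives belong to $L^2_\xi H^\nu_p$, up to a weight, for every $\nu<\sigma-s$.

\textbf{Step 1: the non-radial part.} Let $\chi(r)$ be a cutoff equal to one near $0$ and supported in $r^2<y_0$. Write
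\[
f=\Phi+f_1,\qquad\Phi=\Pi(\chi f),\qquad f_1=(1-\Pi)(\chi f)+(1-\chi)f .
\]
Both parts are supported over $U$ and decay fast in $L^2$.

Since $T(\chi f)=\chi h$, Proposition \ref{prop:1d}(ii) shows that $(1-\Pi)(\chi f)$ lies in $L^2_\xi H^{\nu+1}_p$, up to a weight. The same is true of $(1-\chi)f$. Indeed, where $r>0$, the gradient $\nabla_pf$ is a combination of $Z_0f$ and of $R_kf=-Y_kh$ with smooth coefficients.

These statements also apply to all $\xi$-derivatives. Hence $f_1$ has order $\sigma+1-s$ in $L^2$, and therefore
\begin{equation}\label{eq:f1}
f_1\text{ has order }\sigma+1-2s\text{ in }\cH^s .
\end{equation}

\textbf{Step 2: gain in $L^2$.} By \eqref{eq:f1}, $\Phi=f-f_1$ has order $\sigma$ in $\cH^s$. This function is radial in $p$, and smooth in $\xi$ with values in $L^2$. By Proposition \ref{prop:1d}(iii), it has order $\sigma+s$ in $L^2$. Since $1-s>s$, so does $f$. The cutoff $\zeta$ was arbitrary, so $G$ has order $\sigma+s$ in $L^2$. The second part of Lemma \ref{lem:para} is now available.

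\textbf{Step 3: the radial part.} Let $u=P_\lambda\Phi$. Then $u=O(\lambda^\sigma)$ in $\cH^s$ and $u=O(\lambda^{\sigma+s})$ in $L^2$. The function $P_\lambda u$ is smooth, radial and compactly supported in $p$. So, for the measure $d\xi\,dp$, Proposition \ref{prop:1d}(i) gives
\begin{equation}\label{eq:orth}
0=\langle h,P_\lambda u\rangle=\langle P_\lambda h,u\rangle .
\end{equation}
The transport has disappeared from the equation.

Commuting $P_\lambda$ with $\kappa^{-1/2}$ produces an operator $\lambda\cP_\lambda$. Thus \eqref{eq:h}, Lemma \ref{lem:para}, Lemma \ref{lem:Q}(i) and \eqref{eq:f1} show that
\[
P_\lambda h=\kappa^{-1/2}Q(G,u)+P_\lambda g+e_\lambda,\qquad e_\lambda=O(\lambda^{\sigma+\eps})\quad\text{in }\cH^{-s},
\]
for some $\eps\in(0,s]$. The term $\kappa^{-1/2}Q(G,P_\lambda f_1)$ is part of $e_\lambda$. Moreover $P_\lambda g=O(\lambda^\sigma)$ in $L^2$.

Insert this into \eqref{eq:orth}. Since $dw=\kappa^{-1/2}dv_n$, we may apply Lemma \ref{lem:Q}(ii) with $\omega=1/\kappa$ at each $(t,x',Y)$. We obtain
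\[
c\|\jv^{-N}u\|_{\cH^s}^2\le C\|\jv^Nu\|^2_{L^2}+|\langle P_\lambda g,u\rangle|+|\langle e_\lambda,u\rangle|=O(\lambda^{2\sigma+\eps}).
\]
So $\Phi$ has order $\sigma+\eps/2$ in $\cH^s$. Together with \eqref{eq:f1}, this raises the order of $f$ by an amount that is bounded below for bounded $\sigma$. Iterating proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm1}, \ref{thm2}, \ref{thm3} and Corollary \ref{cor}]
By Proposition \ref{prop:grazing}, every derivative of $f$ in $(\xi,Y,w)$ lies in $L^2$ with a polynomial weight. Since $f$ decays fast, interpolation and Sobolev embedding show that all these derivatives decay fast in $L^\infty$.

A smooth function of $Y\in\R^2$ that depends only on $|Y|$ is a smooth function of $y=|Y|^2/2\ge0$. Its $k$-th derivative in $y$ is controlled by $2k$ derivatives in $Y$ \cite{Whi}. Thus $F$ is smooth in $(t,x,v)$ up to $y=0$, with fast decay. This proves Theorem \ref{thm2}, in both cases (N) and (L).

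Near an interior point we repeat the proof of Proposition \ref{prop:conormal} in the original variables, taking for $\bA=\bB$ the translations of $(t,x,v)$. Lemma \ref{lem:para} is unchanged, and Lemma \ref{lem:comm} becomes $[X,P_\lambda]=\cP_\lambda$. Lemma \ref{lem:bdry} needs no reflection, and Lemma \ref{lem:W} is not needed. Hence $F$ is smooth in the interior.

Under the hypotheses of Theorem \ref{thm1}, every set $\cN_{t,x}$ is empty. Under those of Corollary \ref{cor}, every such set equals $\{0\}$. A finite covering therefore gives the global statements. Finally, any given derivative is reached after finitely many steps. When $\cN_{t,x}$ is empty, each step involves only the norms in the definition of an admissible density and the lower bound on the mass. This gives the estimate in Theorem \ref{thm1}.
\end{proof}

\end{document}
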